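# Non-uniqueness of finite-energy weak solutions of the relativistic Vlasov–Maxwell and Nordström–Vlasov systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the weak solutions of DiPerna–Lions for the relativistic Vlasov–Maxwell system, and those of Calogero–Rein for the Nordström–Vlasov system, are not unique. The systems are three-dimensional and unforced. The initial density is Hölder continuous and compactly supported, and the initial field lies in $H^\sigma$ for any prescribed $\sigma<1$. The two solutions separate immediately, while remaining bounded, compactly supported in phase space and energy conserving. The exponent is sharp: for $\sigma>1$ we prove uniqueness in the same class.

## 1. Introduction

Let $x,p\in\mathbb R^3$, $p^0=\sqrt{1+|p|^2}$, $\hat p=p/p^0$ and $T_p=\partial_t+\hat p\cdot\nabla_x$. The relativistic Vlasov–Maxwell system **(VM)** is
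$$T_pf+K(p)F\cdot\nabla_pf=0,\qquad F=(E,B),\qquad K(p)F=E+\hat p\times B,$$
$$\partial_tE=\operatorname{curl}B-\int\hat pf\,dp,\quad \partial_tB=-\operatorname{curl}E,\quad \operatorname{div}E=\int f\,dp,\quad\operatorname{div}B=0 .$$
The Nordström–Vlasov system **(NV)** is
$$T_pf+K(p)F\cdot\nabla_pf=4f\,T_p\phi,\qquad F=\nabla_{t,x}\phi,\qquad K(p)F=-(T_p\phi)\,p-\frac{\nabla_x\phi}{p^0},$$
$$\Box\phi:=\partial_t^2\phi-\Delta\phi=-\mu,\qquad \mu=\int f\,\frac{dp}{p^0}.$$
For (VM), the statement $F_0\in H^\sigma$ about initial data includes the divergence constraints. For (NV) it means $(\phi,\partial_t\phi)(0)\in H^{\sigma+1}\times H^\sigma$.

### Previous results

Global finite-energy weak solutions were constructed for (VM) by DiPerna and Lions [DL] (see also [R]). For (NV) they were constructed by Calogero and Rein [CR], with $F_0\in H^\sigma$, $\sigma>1/2$. As [CR] points out, it was not known for either system whether these solutions are unique or conserve energy.

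For smooth data, global classical solutions are now known for (NV) [C] and, in a recent preprint, for (VM) [O]. Cheverry and Ibrahim [CI] obtain local existence and uniqueness for (VM) with $F_0\in H^1$ and $f_0$ bounded and compactly supported in momentum. Jabin and Masmoudi [JM] show that the flow in a *given* finite-energy vacuum field is unique.

For Vlasov–Poisson, non-uniqueness is known for a forced one-dimensional equation [I]. Huang, Wu and Xiong [HWX] recently proved it for the unforced three-dimensional equation, using particle beams of unbounded velocity. Bounded, compactly supported Vlasov–Poisson solutions are unique [L]. I know of no earlier non-uniqueness result for (VM) or (NV).

### New results

Let $\mathcal W_T$ be the class of distributional solutions on $[0,T]$ such that $F\in L^\infty_tL^2_x$ and $f\ge0$ is bounded with compact support in $[0,T]\times\mathbb R^6$. We use the representative that is weakly continuous in time.

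Solutions in $\mathcal W_T$ conserve the energy $\iint p^0f+\frac12\int|F|^2$. Indeed, the sources lie in $L^\infty_tL^2_x$, so one can test the Vlasov equation with $p^0$ and use the linear energy identity for the field.

**Theorem 1.** *Let $\sigma<1$ and $0<\beta<1$. For each of (VM) and (NV) there are data $0\le f_0\in C^\beta_c(\mathbb R^6)$ and $F_0\in H^\sigma$, of arbitrarily small norm, that admit two solutions $(f^0,F^0),(f^1,F^1)\in\mathcal W_1$ with $f^0(t)\ne f^1(t)$ along a sequence $t\downarrow0$.*

*Both solutions are weak limits of classical solutions whose data converge to $(f_0,F_0)$ in $C^\beta\times H^\sigma$. Both extend to finite-energy weak solutions for all $t\ge0$.*

**Theorem 2.** *Let $\sigma>1$ and $\beta>0$. For either system, data $0\le f_0\in C_c^\beta$, $F_0\in H^\sigma$ admit at most one solution in $\mathcal W_T$.*

Theorem 1 is the main result. Theorem 2 shows that its range of $\sigma$ is optimal up to the endpoint; for (VM) it overlaps with [CI]. Section 8 answers the other question of [CR] by showing that their solutions always conserve energy. Energy conservation for general weak solutions of (VM) is not addressed here.

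### The mechanism

We place small clouds of particles at points $x_n\to0$. A difference in the motion of cloud $n+1$ creates a dipole field, which slightly displaces cloud $n$. Pulses of two crossing vacuum waves then amplify this displacement. Their averaged (ponderomotive) force makes the particles follow a kicked-rotor map. A perturbation of cloud $N$ thus reaches cloud $1$, with a lower bound on its size independent of $N$. We then let $N\to\infty$.

This architecture, a seeded cascade of packets coupled by dipole fields, is also that of [HWX]. The main new ingredient is an amplifier made of vacuum radiation and arbitrarily small in $H^\sigma$. We must also deal with each cloud's own field, which is much larger than the signal it has to detect. We compensate for it in the initial data.

### Quoted tools

* **Classical solutions** [GS; CR, Prop. 2]. Smooth data, with $f_0$ compactly supported and field data having bounded derivatives of all orders, launch a unique classical solution. It continues as long as the momentum support is bounded. By the local energy estimate, it is determined in a backward light cone by the data on the base.
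* **Weak stability** [DL; R; CR, §3]. A sequence in $\mathcal W_T$ with uniform bounds, a common support and convergent data has a subsequence converging weakly to a solution. Along it, $f(t)$ converges weakly for every $t$.

## 2. Retarded fields

A *particle* $\Gamma$ is a characteristic $Z=(X,P)$ together with a weight $Q$. For (VM), $Q=1$. For (NV), $Q(t)=\exp[\phi(t,X(t))-\phi(0,X(0))]$. With $\omega=(P,Q)$,
$$\dot X=\hat P,\qquad \dot\omega=\mathcal N(\omega)F(t,X),\tag{2.1}$$
where $\mathcal N$ is smooth and its $P$-component is $K(P)$.

We distribute particles according to the measure $d\mathfrak m=f_0(z)\,dz$ on initial points. The flow has Jacobian $Q^{-3}$, and $f(t)=Z(t)_\#(Q\,\mathfrak m)$. In this section $\omega$ stays in a compact subset of $\mathbb R^3\times(0,\infty)$.

Extend each particle to $t<0$ with $\omega$ constant. Given $(t,x)$, define the retarded time $t_r$ by $t-t_r=r=|R|$, where $R=x-X(t_r)$. Then $r\asymp|x-X(t)|$. The Liénard–Wiechert potential of the particle is
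$$U_\Gamma=\frac{\mathsf j(\omega)}{4\pi(r-R\cdot\hat P)}\bigg|_{t_r},\qquad \mathsf j=(1,\hat P)\ \text{ for (VM)},\quad \mathsf j=-Q/P^0\ \text{ for (NV)}.$$
With $\mathbf n=R/r$ we have $\nabla_{t,x}t_r=(1,-\mathbf n)/(1-\mathbf n\cdot\hat P)$. Hence the field of the particle has the form
$$F_\Gamma=k_2(R,\omega(t_r))+k_1(R,\omega(t_r))\,\dot\omega(t_r),\tag{2.2}$$
where $k_i$ is smooth for $R\neq0$ and homogeneous of degree $-i$ in $R$.

Particles with $r\in[\varrho,\varrho+d\varrho]$ lie, at time $t-\varrho$, in a shell of radius $\varrho$ and thickness $O(d\varrho)$. Therefore
$$\mathfrak m(r\in d\varrho)\lesssim\|f_0\|_\infty\,\varrho^2\,d\varrho.\tag{2.3}$$

The field $\int F_\Gamma\,d\mathfrak m$ solves the field equations with the sources of $f$, so it differs from $F$ by a vacuum field. Its initial value $\mathcal Ff_0$ depends only on $f_0$, and linearly. Indeed, for $t\le0$ its potential has spatial Fourier transform
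$$\int\frac{\mathsf j(p,1)\,e^{-it\hat p\cdot\xi}\,\widehat{f_0}(\xi,p)}{|\xi|^2-(\hat p\cdot\xi)^2}\,dp .$$
For $f_0$ supported in a fixed compact set and $s\ge0$, the components of the field therefore satisfy
$$\|\mathcal Ff_0\|_{H^{1+s}}\lesssim\|f_0\|_{L^2_pH^s_x}.\tag{2.4}$$

A particle in uniform motion with $Q=1$ has field $\mathcal C(x-X(t),P)$, where $\mathcal C(R,p)$ is smooth for $R\ne0$ and homogeneous of degree $-2$ in $R$. Its potential is $\mathsf j/(4\pi\sqrt{|R|^2-|R\times\hat p|^2})$. From this formula,
$$K(0)\,\mathcal C(R,p)\ \text{ is even in }p,\qquad K(0)\,\mathcal C(R,0)=\pm\frac{R}{4\pi|R|^3}.\tag{2.5}$$

## 3. The amplifier

### 3.1 Scales and notation

We may assume $1/2<\sigma<1$. Put $\delta=(1-\sigma)/10$ and $\gamma=(1-\beta)/100$. We choose $D$ large, then $\ell_1$ small, and set $\ell_{n+1}=\ell_n^{1+\gamma}$. The quantities of *level* $n$, usually written without the index, are as follows.

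| Quantity | Role |
|---|---|
| $\Lambda=\ell^{-\delta}$ | gain per pulse |
| $\tau=\Lambda^{-1}$ | time scale and distance from the origin |
| $\alpha=\ell\Lambda$ | particle speed |
| $\lambda=\ell\Lambda^{-2}$ | wavelength |
| $h=\lambda/\alpha=\Lambda^{-3}$ | duration of a pulse |
| $m=\ell^D$ | mass of the cloud |
| $\varepsilon=m^\gamma$ | initial radius of the cloud |

Note that $m_{n+1}=m\varepsilon$ and $m\le\varepsilon^{100}$. Let $x_n=\tau e_1$ and $\mathcal B=B(x_n,\ell)$.

Constants in $\lesssim$ and $O(\cdot)$ may depend on $\delta,\gamma,D$, but not on $\ell_1$, on $n$, or on the number of levels. The symbol $o(1)$ refers to $\ell_1\to0$, with the same uniformity.

We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\lesssim\ell^{-C}B$ with an **absolute** exponent $C$, independent of $D$. Only finitely many such exponents occur, and we take $\gamma D$ larger than all of them. Thus
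$$A\prec\varepsilon B\quad\Longrightarrow\quad A=o(B).$$

### 3.2 The wave

Let $J_{\max}=\lceil2D/\delta\rceil$. Fix $g\in C_c^\infty(0,1)$ with $\kappa:=\int g^2=1/(10J_{\max})$.

An *amplifier* is specified by a time $t_0\in[2\tau,3\tau]$, a unit vector $e$, and an integer $0\le J\le J_{\max}$. Put $t_j=t_0+j\Lambda h$, so that $t_J-t_0=o(\tau)$. Choose an orthonormal frame $(e,e_\circ,e_\bullet)$ with $e_\bullet\perp e_1$, and let $\nu_\pm=(e_\bullet\pm e)/\sqrt2$. Define
$$a(t)=-\alpha\lambda^2\sum_{0\le j<J}g\Big(\frac{t-t_j}h\Big)\cos\frac{t-t_j}\lambda,$$
$$w_\pm=\alpha^{-1}a''\big(t-\nu_\pm\cdot(x-x_n)\big),\qquad W=w_++w_-.$$
Let $\Pi$ be the field of the vector potential $A=\alpha We_\circ$ for (VM), and of $\phi=\alpha W$ for (NV).

Then $|\Pi|\lesssim\Lambda^3$ and $|\nabla_{t,x}\Pi|\prec1$. Since $\ell=o(h)$, both $W$ and $\Pi$ vanish on $\mathcal B$ outside the time intervals $(t_j,t_j+h)$. The plane wave $\Pi$ has infinite energy, so we localize it.

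**Lemma 3.1.** *There is a smooth vacuum field $S$ with the following properties.*

(a) *$\|S(0)\|_{H^\sigma}\lesssim\ell^{3\delta}$ and $\|S(0)\|_{H^1}\lesssim\Lambda^7$.*

(b) *$S$ and its potential vanish unless $\big||x-x_n|-|t-t_0|\big|\le\tau/10$.*

(c) *$|S-\Pi|\le m^3$ on $\mathbb R\times\mathcal B$.*

(d) *$|S|\le m^3$ if $|x-x_n|\ge\tau/2$ and $x-x_n$ makes an angle at most $1/10$ with $e_1$ or $-e_1$.*

*Proof.* Translate $x_n$ to $0$ and fix $\nu=\nu_\pm$. On the plane $\nu^\perp$ take a cutoff $\chi$ at scale $\ell$, equal to $1$ for $|y|\le2\ell$ and to $0$ for $|y|\ge3\ell$. Set
$$\psi_\nu(t,x)=\frac1{2\pi}\int_{\nu^\perp}\chi(y)\,\frac{a'(t-|x-y|)-a'(t+|x-y|)}{|x-y|}\,dy .$$
This is a superposition of smooth spherical waves. So $\Box\psi_\nu=0$, and $\psi_\nu$ has the support property (b).

Write $x=x_\perp+z\nu$, and let $\bar\chi(\varrho)$ be the mean of $\chi$ on the circle of radius $\varrho$ about $x_\perp$. Polar coordinates and one integration by parts give
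$$\psi_\nu=\chi(x_\perp)\big[a(t-z)+a(t+z)\big]+\int_{|z|}^\infty\partial_r\Big[\bar\chi\big(\sqrt{r^2-z^2}\big)\Big]\big[a(t-r)+a(t+r)\big]dr.\tag{3.1}$$
In region (c), $\chi(x_\perp)=1$. In region (d), $|x_\perp|\ge|x|/2$ because $|\nu\cdot e_1|\le1/\sqrt2$, and so $\chi(x_\perp)=0$.

In both regions the amplitude $\partial_r[\bar\chi]$ is supported in an $r$-interval of length $O(\ell)$, on which $\sqrt{r^2-z^2}\gtrsim\max(\ell,|z|)$. Its $(x,r)$-derivatives of order $k$ are therefore $O(\ell^{-1-k})$. Since $h\ge\ell$, each integration by parts against $e^{\pm ir/\lambda}$ gains a factor $\lambda/\ell=\ell^{2\delta}$. Hence the integral in (3.1) and its derivatives are smaller than any fixed power of $\ell$ in both regions.

Put $\Psi_\pm=\frac12(\partial_t-\nu_\pm\cdot\nabla)\psi_{\nu_\pm}$. Up to such errors, this equals $a'(t-\nu_\pm\cdot x)$ on $\mathcal B$. Let $S$ be the field of
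$$A=\sum_\pm\operatorname{curl}(\Psi_\pm\,\nu_\pm\times e_\circ)\ \text{ for (VM)},\qquad \phi=\sum_\pm\partial_t\Psi_\pm\ \text{ for (NV)}.$$
It is a vacuum field satisfying (b)–(d).

The spatial Fourier transform of each spherical wave is bounded by $4\pi|\hat a(|\xi|)|$. By Minkowski's inequality,
$$\|\partial^k\psi_\nu(t)\|_2\lesssim\ell^2\|a^{(k+1)}\|_2\lesssim\ell^2\alpha\lambda^{1-k}.$$
Taking $k=3,4$ gives $\|S(0)\|_2\lesssim\ell\Lambda^5$ and $\|S(0)\|_{H^1}\lesssim\Lambda^7$. Interpolation gives $\|S(0)\|_{H^\sigma}\lesssim\ell^{1-\sigma}\Lambda^7=\ell^{3\delta}$. ∎

### 3.3 Motion in the wave

A *test motion* with force $b$ is a solution $Z=(X,P)$ of
$$\dot X=\hat P,\qquad\dot P=K(P)\Pi(t,X)+b(t),\qquad|b|\le\ell^2,$$
for times in $[0,4\tau]$. It is *centered* if $|Z(0)-(x_n,0)|\le\ell^2$.

At the times $t_j$ we use the variables $y=(X-x_n)/\lambda$ and $u=P/\alpha$. The *phase* at $t_j$ is $\operatorname{dist}(y\cdot e,\sqrt2\pi\mathbb Z)$.

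**Lemma 3.2.** *Let $Z$ be a centered test motion with force $b$, and let $Z'$ be a test motion with force $b'$.*

(i) *$|X-x_n|\le\ell/2$ and $|P|\lesssim\alpha$ on $[0,4\tau]$.*

(ii) *Suppose the interval between $t'$ and $t$, in either order, meets $k$ of the periods $(t_j,t_{j+1})$. As long as $|Z-Z'|\le\ell^2$ on that interval,*
$$|Z-Z'|(t)\prec\Lambda^k\big(|Z-Z'|(t')+\sup|b-b'|\big),$$
*with the supremum taken over that interval.*

(iii) *Suppose $Z'$ is also centered, and $Z$ has phase at most $1/3$ at $t_j$, where $j<J$. Suppose that the difference $Z'-Z$ at $t_j$ is*
$$(\Delta y,\Delta u)=d\,\big((e,0)+o(1)\big),\qquad 0<d=o(1),$$
*and that $|b-b'|=o(\Lambda^4\lambda d)$ on $[t_j,t_{j+1}]$. Then at $t_{j+1}$, for some $c\in[\kappa/2,1]$,*
$$\Delta u=c\,d\,(e+o(1)),\qquad\Delta y=c\,\Lambda d\,(e+o(1)).$$

*Proof.* On a period use the time $s=(t-t_j)/h\in[0,\Lambda]$. The ball $\mathcal B$ corresponds to $|y|\le\Lambda^2$, and $\alpha\Lambda^2=o(1)$. So on $\mathcal B$,
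$$w_\pm=g(s)\cos(s/\alpha-\nu_\pm\cdot y)+o(1),$$
together with $y$-derivatives. Also $hb/\alpha=O(\ell\Lambda^{-4})$. We first extend the definition of $u$ to the pulse $0<s<1$.

For (VM), put $P=\alpha(u-We_\circ)$. Then
$$\frac{dy}{ds}=\frac{u-We_\circ}{P^0},\qquad\frac{du}{ds}=\frac{u\cdot e_\circ-W}{P^0}\nabla_yW+\frac{hb}\alpha .$$

For (NV), put $\mathbf W=\nu_+w_++\nu_-w_-$ and $e^{\alpha W}P=\alpha(u+\mathbf W)$. Using $\alpha\,\partial_s\mathbf W=-\nabla_yW$, we get
$$\frac{dy}{ds}=\frac{e^{-\alpha W}(u+\mathbf W)}{P^0},\qquad\frac{du}{ds}=\frac{1-e^{\alpha W}/P^0}{\alpha}\nabla_yW-\Big(\frac{dy}{ds}\cdot\nabla_y\Big)\mathbf W+e^{\alpha W}\frac{hb}\alpha .$$

For $|u|\le1$ we have $P^0=1+O(\alpha^2)$. So in both cases the vector field is $V(s,s/\alpha,y,u)$ plus a term that is $o(1)$ in $C^1_{y,u}$. Here $V$ has bounded derivatives and is $2\pi$-periodic in its second argument.

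In averaging over that argument, the terms linear in $w_\pm$ drop out. So does $(\mathbf W\cdot\nabla)\mathbf W$, because $\nu_+\perp\nu_-$. What remains of the force is $-W\nabla W$, and the mean of $W^2$ is $g^2(1+\cos(\sqrt2\,y\cdot e))$. Both systems therefore have the averaged equations
$$\frac{dy}{ds}=u,\qquad\frac{du}{ds}=\frac{g(s)^2}{\sqrt2}\sin(\sqrt2\,y\cdot e)\,e.\tag{3.2}$$
Write $\bar V$ for this averaged vector field. The near-identity change of variables by $\alpha\int_0^{s/\alpha}(V-\bar V)(s,\vartheta,y,u)\,d\vartheta$ removes the oscillating part. By Gronwall's inequality, the map from $s=0$ to $s=1$ is $o(1)$-close in $C^1$ to that of (3.2).

For $1\le s\le\Lambda$ the equations are simply
$$\frac{dy}{ds}=\frac u{\sqrt{1+\alpha^2|u|^2}},\qquad \frac{du}{ds}=\frac{hb}\alpha.$$

*Part (i).* At $t_0$ we have $(y,u)=o(1)$. Each period changes $u$ by at most $\kappa+o(1)$. Hence $|u|\le1/8$ and $|y|\lesssim\Lambda$ until $t_J$. Afterwards the particle travels at most $2\tau\alpha(1/8+o(1))=\ell/4+o(\ell)$.

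*Part (ii).* Within one period the flow has Lipschitz constant $O(\Lambda)$ in $(y,u)$, in both time directions. Replacing $b$ by $b'$ changes the result by
$$O(\Lambda^2h\alpha^{-1}\sup|b-b'|)=O(\Lambda^{-4}\lambda^{-1}\sup|b-b'|).\tag{3.3}$$
Iterate at most $J_{\max}$ times, and convert to the variables $(X,P)$ only at the two ends.

*Part (iii).* By (3.3) we may assume $b'=b$. Consider a solution of (3.2) starting with phase at most $1/2$ and $|u|\le1/8$. Its phase stays below $0.7$, so $\cos(\sqrt2\,y\cdot e)\ge1/2$.

The linearization in the direction $(e,0)$ is
$$\xi''=g^2\cos(\sqrt2\,y\cdot e)\,\xi,\qquad \xi(0)=1,\quad \xi'(0)=0.$$
It gives $\kappa/2\le\xi'(1)\le2\kappa$. Integrating the derivative of the pulse map along the segment between the two states, we get $\Delta u=cd(e+o(1))$ and $\Delta y=O(d)$ at $s=1$. The rest of the period adds $\Lambda cd(e+o(1))$ to $\Delta y$. ∎

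Let $Z^*_z$ be the test motion with $b=0$ and initial point $z$. Let $\mathcal G$ be the open set of $z$ with $|z-(x_n,0)|<\varepsilon/2$ such that $Z^*_z$ has phase less than $1/4$ at every $t_j$.

**Lemma 3.3.** *$\varepsilon^6\prec|\mathcal G|$.*

*Proof.* At time $t_0$ consider the segments
$$(y,u)=(y_\perp+\xi e,\ u_\perp+\vartheta\xi e),\qquad0<\xi<\varepsilon,$$
where $y_\perp,u_\perp\perp e$ have length at most $\varepsilon$ and $|\vartheta|\le\ell$. Fix one segment, and let $\eta_j(\xi)$ be the value of $y\cdot e$ at $t_j$. Reflection in $e^\perp$ preserves the wave, so $\eta_j(0)=0$.

Let $\mathcal I=(-\frac14,\frac14)+\sqrt2\pi\mathbb Z$ and $A_j=\{\xi:\eta_0,\dots,\eta_j\in\mathcal I\}$. For $j<J$, the infinitesimal form of Lemma 3.2(iii) gives $\eta_j'\asymp\Lambda^j$ and $\eta_{j+1}'\asymp\Lambda^{j+1}$ on $A_j$.

Call a component of $A_j$ *full* if it has $0$ as an endpoint, or if $\eta_j$ maps it onto a component of $\mathcal I$. The image of a full component under $\eta_{j+1}$ is an interval that starts at $0$ or has length $\gtrsim\Lambda$. In either case, images of full components of $A_{j+1}$ cover a fixed fraction of it. By the derivative bounds, the total length of the full components decreases by at most a constant factor at each step. Since $J\le J_{\max}$, we get $|A_J|\gtrsim\varepsilon$.

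The volume element is $\xi\,d\xi\,d\vartheta\,dy_\perp du_\perp$. So these states fill a volume $\gtrsim\lambda^3\alpha^3\ell\,\varepsilon^6$ in $(x,p)$. Free transport back to time $0$ preserves volume and takes them to within $o(\varepsilon)$ of $(x_n,0)$. ∎

## 4. Configurations

A *stage* of level $n$ consists of an amplifier, with vacuum field $S_n$, and a function $f_n\in C_c^\infty(\mathbb R^6)$ such that
$$\operatorname{supp}f_n\subset\{|z-(x_n,0)|\le\ell^2\},\qquad\int f_n=m,\qquad0\le f_n\le m\varepsilon^{-7}.$$

We cancel the initial field of $f_n$ near the origin. Let $H_n$ be a vacuum field whose data are supported in $|x|\le\tau/2$ and equal $\mathcal Ff_n$ on $|x|\le\tau/4$. For (NV), obtain it by multiplying $(\phi,\partial_t\phi)$ by a cutoff at scale $\tau$. For (VM), $E$ and $B$ are divergence free on $|x|\le\tau/2$; write them as curls by Poincaré's formula and cut off the potentials.

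These operations are linear, and the particles are at distance $\gtrsim\tau$ from that ball. By Kirchhoff's formula, for $0\le t\le1$,
$$H_n=\int H(t,x;z)f_n(z)\,dz,\qquad|H|+|\nabla_{t,x,z}H|\prec1.\tag{4.1}$$

The data of the stage are $\big(f_n,\ \mathcal Ff_n-H_n(0)+S_n(0)\big)$. They vanish for $|x|\le\tau/4$.

A *configuration* is a sum of stages of levels $n,n+1,\dots,N$. By Section 2, the field of its solution is
$$F=\sum_{k=n}^N(S_k+G_k),\qquad G_k=\int F_\Gamma\,f_k(z)\,dz-H_k .$$
Since $\tau_k=o(\tau_{k-1})$, finite speed of propagation gives:

> **Causality.** In the cone $|x|+t\le10\tau_k$, the solution does not depend on the stages of level less than $k$.

**Lemma 4.1.** *A configuration of levels $n,\dots,N$ has a classical solution on $[0,1]$. With $m,\varepsilon,\alpha,\tau,\mathcal B$ referring to level $n$, it satisfies the following.*

(a) *$\sum_k\|G_k\|_\infty\le m\varepsilon^{-8}$. Hence $F=\Pi_n+O(m\varepsilon^{-8})$ on $[0,4\tau]\times\mathcal B$.*

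(b) *All particles satisfy $|P|+|Q-1|\lesssim\alpha$.*

(c) *A particle of level $k$ stays within $\ell_k/2$ of $x_k$ until time $4\tau_k$. Along it,*
$$F=\mathbf 1_{t\le4\tau_k}\Pi_k+O(m\varepsilon^{-8}),$$
*and for (NV), $\log Q=\mathbf 1_{t\le4\tau_k}\alpha_kW_k+O(m\varepsilon^{-8})$.*

*Proof.* We use descending induction on $n$ and a continuity argument in time. Assume, up to some time, the first bound in (a) and $|P|+|Q-1|\le\alpha^{1/2}$. Then a particle of level $k$ satisfies $|X(t)-x_k|\le\ell_k^2+o(1)\,t$.

Let $j\ne k$ and $d=|x_j-x_k|\ge0.9\max(\tau_j,\tau_k)$. If the particle is in the support of $S_j$, Lemma 3.1(b) gives $t\le3.1\tau_j+|X-x_j|$. Hence $t\lesssim d$ and $|X-x_k|=o(d)$. By Lemma 3.1(d), $|S_j|\le m_j^3$ at the particle.

For $t\ge4\tau_k$ the particle is outside the support of $S_k$, since that support requires $|X-x_k|\ge t/5$.

The confinement in (c), together with the bound $|P|\lesssim\alpha_k$ for $t\le4\tau_k$, follows from Lemma 3.2(i). For $k=n$ apply it directly, with $b=K(P)(F-\Pi_n)$. For $k>n$ apply it in the configuration of levels $k,\dots,N$, using causality and the induction hypothesis.

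The formula for $F$ in (c) now follows from Lemma 3.1(c). Integrating (2.1) gives the formula for $Q$ and also (b).

In particular, $|\dot\omega|\lesssim\Lambda_k^3$ on level $k$. By (2.2), (2.3) and (4.1),
$$\|G_k\|_\infty\lesssim\ell_k^{-C}m_k\varepsilon_k^{-7}.$$
The sum over $k$ is $O_\prec(m\varepsilon^{-7})=o(m\varepsilon^{-8})$. The same estimate holds at $t=0$. Both assumptions therefore hold initially and improve, and the continuation criterion finishes the proof. ∎

**Lemma 4.2.** *Let $k\in\{n,n+1\}$, $t\le4\tau$ and $m\varepsilon^{-8}\le\eta\le3\varepsilon$. Take two configurations, each with first level $n$ or $n+1$, that have the same amplifier at level $k$. Let $\Gamma,\Gamma'$ be level-$k$ particles, one from each, with $|Z-Z'|\le\eta$ on $[0,t]$.*

*If $x,x'\in\mathcal B$, $|x-x'|\le\eta$, and the retarded distance $r$ from $\Gamma$ to $(t,x)$ is at least $100\eta$, then*
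$$|F_\Gamma(t,x)-F_{\Gamma'}(t,x')|\prec\eta\,r^{-3}.$$

*Proof.* Speeds are $o(1)$ and $r\le1$. So the two retarded times, and the two vectors $R$, differ by at most $10\eta$.

We have $|\dot\omega|\prec1$, and $\Pi_k$ and $\alpha_kW_k$ have Lipschitz constants $\prec1$. By Lemma 4.1(c) and (2.1), the retarded values of both $\omega$ and $\dot\omega$ differ by $O_\prec(\eta)$. The times $0$ and $4\tau_k$ cause no difficulty, because $\Pi_k$ and $W_k$ vanish along the particles near those times. Now use (2.2). ∎

## 5. Passing a difference to the next level

Consider two configurations of levels $n,\dots,N$, labelled $0$ and $1$. We call them *separated at level $n$* if there are a unit vector $e$ and a coupling of their level-$n$ particles such that every coupled pair satisfies, at time $4\tau$,
$$q:=|P^1-P^0|\ge\ell^3,\qquad|P^1-P^0-qe|\le q/10,\qquad|X^1-X^0|\le5\tau q.\tag{5.1}$$

**Proposition 5.1.** *Suppose two configurations of levels $n+1,\dots,N$ are separated at level $n+1$. Then there is a single stage of level $n$, with $|\nabla f_n|\lesssim\varepsilon^{-9}$, whose addition to both makes them separated at level $n$.*

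*Proof.* Put
$$\theta=m\varepsilon^2=m_{n+1}\varepsilon.$$
The signal will have size $m_{n+1}$ up to fixed powers of $\ell$, so errors $O_\prec(\theta)$ will be negligible.

Until time $4\tau$, all particles of level greater than $n$ stay within $o(\tau)$ of the origin, whether or not a stage is added. Their retarded distance to points of $\mathcal B$ is thus $\tau(1+o(1))$.

**Step 1: the signal.** Let $\bar G^i$ be the field $G_{n+1}$ of configuration $i$ before anything is added. By (2.2) and (4.1),
$$|\bar G^i|\prec m_{n+1}\quad\text{on }[0,4\tau]\times\mathcal B.\tag{5.2}$$
Let $\bar q$ be the integral of $q$ over the given coupling. Then $\bar q\ge m_{n+1}\ell^4$, so $\theta\prec\varepsilon\bar q$.

Take $(t,x)\in[2\tau,4\tau]\times\mathcal B$. By Huygens' principle, $H_{n+1}(t,x)=0$. All retarded times exceed $t_\sharp:=4\tau_{n+1}$. By Lemma 4.1(c), the motion after $t_\sharp$ is uniform with $Q=1$, up to errors $O(m_{n+1}\varepsilon_{n+1}^{-8})=O(\varepsilon)$ in $X$, $\omega$ and $\dot\omega$. Therefore
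$$\bar G^i(t,x)=\int\mathcal C\big(x-Y^i(t),P^i(t_\sharp)\big)+O_\prec(\theta),\qquad Y^i(t)=X^i(t_\sharp)+(t-t_\sharp)\hat P^i(t_\sharp),$$
where the integral is over the coupling.

By (5.1) at level $n+1$, we have $Y^1-Y^0=t(P^1-P^0)+o(\tau q)$. So the difference of the two integrands is $O(q/\tau^2)$. By (2.5), applying $K(0)$ to that difference gives
$$\mp\frac t{4\pi\tau^3}(\mathrm{Id}-3e_1\otimes e_1)(P^1-P^0)+o(q/\tau^2).$$
The matrix has singular values $1,1,2$. The second condition in (5.1) therefore prevents cancellation in the integral. We obtain a fixed unit vector $v$ such that, on $[2\tau,4\tau]\times\mathcal B$,
$$|\bar G^1-\bar G^0|\lesssim\bar q/\tau^2,\qquad v\cdot K(0)(\bar G^1-\bar G^0)\gtrsim\bar q/\tau^2.\tag{5.3}$$

**Step 2: choice of the amplifier.** Define the predicted displacement $\Xi$ by
$$\ddot\Xi(t)=K(0)(\bar G^1-\bar G^0)(t,x_n),\qquad\Xi(0)=\dot\Xi(0)=0 .$$
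Let $t_0$ maximize $|\Xi|$ on $[2\tau,3\tau]$. Put $L=|\Xi(t_0)|$ and $e=\Xi(t_0)/L$.

By (5.3), the second difference of $v\cdot\Xi$ at the times $2\tau,\frac52\tau,3\tau$ is $\gtrsim\bar q$. Together with (5.2) and Taylor's formula, this gives
$$\bar q\lesssim L\prec m_{n+1},\qquad|\dot\Xi(t_0)|\lesssim L/\tau.\tag{5.4}$$
Choose integers $J$ and $I$ with
$$\Lambda^{-2}<\Lambda^JL/\lambda\le\Lambda^{-1},\qquad\varepsilon^{-10}\le\Lambda^I<\Lambda\varepsilon^{-10}.$$
Then $\Lambda^J\prec1/m_{n+1}\prec\Lambda^J$. Hence $I<J\le J_{\max}$, and
$$\Lambda^J\theta\prec\varepsilon,\qquad m\varepsilon^{-8}\le\Lambda^I\theta.\tag{5.5}$$
We use the amplifier $(t_0,e,J)$, with plane wave $\Pi$. Up to time $t_I$ we must track the cloud's own field accurately. After $t_I$, the crude bound $m\varepsilon^{-8}$ will suffice.

**Step 3: adding a stage does not change the signal.** Add to configuration $i$ any stage with this amplifier. For $t\le4\tau$ and $x,x'\in\mathcal B$ with $|x-x'|\le3\varepsilon$, we claim that
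$$(F-\Pi)(t,x)=G_n(t,x)+\bar G^i(t,x')+O_\prec(\theta).\tag{5.6}$$
The terms $S_n-\Pi$ and $S_k$ for $k>n$ contribute $O(m^3)$. For $k\ge n+2$ we have $|G_k|\lesssim\ell_k^{-C}m_k$ on $\mathcal B$, and these bounds sum to $O_\prec(\theta)$.

By causality, the particles of level $n+1$ are unchanged until $t_\sharp$. By Lemma 4.1(c), they change by $O(m\varepsilon^{-8})$ afterwards. Lemma 4.2 with $\eta=3\varepsilon$, together with (4.1), gives $G_{n+1}(t,x)-\bar G^i(t,x')\prec m_{n+1}\varepsilon$. This proves (5.6).

**Step 4: choice of the cloud.** By Lemma 3.3 there is $f^{\rm tr}\in C_c^\infty(\mathcal G)$ of mass $m$ with $0\le f^{\rm tr}\le m\varepsilon^{-7}/2$. Add it, with the amplifier, to configuration $0$. Call the result the *trial solution*.

For $z\in\mathcal G$, let $Z_z^{\rm tr}$ be the trial characteristic starting at $z$. Let $\tilde Z_z$ be the trial characteristic determined by
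$$\tilde Z_z(t_I)=Z_z^*(t_I),$$
and put $\Theta(z)=\tilde Z_z(0)$.

While these characteristics stay near $Z_z^*$, they are test motions with $|b|\lesssim m\varepsilon^{-8}$. By Lemma 3.2(ii) and continuity, both stay within $O_\prec(m\varepsilon^{-18})$ of $Z^*_z$ on $[0,t_I]$. The map $\Theta$ is a composition of two flows, so it is injective. By the Jacobian formula of Section 2, its Jacobian is $1+o(1)$.

Let $\chi_\theta$ be a standard mollifier on $\mathbb R^6$ at scale $\theta$, and set
$$f_n=\chi_\theta*\Theta_\#f^{\rm tr}.$$
This function has mass $m$ and is supported within $\varepsilon$ of $(x_n,0)$. It satisfies $0\le f_n\le m\varepsilon^{-7}$ and $|\nabla f_n|\lesssim m\varepsilon^{-7}/\theta=\varepsilon^{-9}$. We add this stage to both configurations.

Label the new particles by $(z,\zeta)$, with the measure $f^{\rm tr}(z)\chi_\theta(\zeta)\,dz\,d\zeta$. Let $Z^i$ be the particle of solution $i$ that starts at $\Theta(z)+\zeta$. This couples the level-$n$ particles of three solutions: the trial solution, solution $0$ and solution $1$.

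Comparing $Z^i$ with $\tilde Z$ by Lemma 3.2(ii), we find that
$$Z^*,\ Z^{\rm tr},\ \tilde Z,\ Z^0,\ Z^1\ \text{ are within }\eta:=m\varepsilon^{-19}\text{ of each other on }[0,t_I].\tag{5.7}$$

**Step 5: the cloud's own field.** Let $G_n$ and $G_n'$ belong to any two of the three solutions. Let $t\le t_I$ and $x,x'\in\mathcal B$ with $|x-x'|\le\eta$.

For coupled pairs with $r\le\varepsilon^9$, estimate the two fields separately by (2.2) and (2.3). For the other pairs use Lemma 4.2. For $H_n$ use (4.1). Since $m\le\varepsilon^{100}$, this gives
$$|G_n(t,x)-G_n'(t,x')|\prec m\varepsilon^{-7}\varepsilon^9+m\eta\,\varepsilon^{-27}\lesssim\theta.\tag{5.8}$$

Let $\tilde b,b^0,b^1$ be the forces $K(P)(F-\Pi)$ along $\tilde Z,Z^0,Z^1$. By (5.6)–(5.8), $|b^0-\tilde b|\prec\theta$ on $[0,t_I]$. Also $|Z^0(0)-\tilde Z(0)|\le\theta$. Lemma 3.2(ii) and the definition of $\tilde Z$ give
$$|Z^0-Z^*|(t_I)\prec\Lambda^I\theta .$$
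Applying the lemma again and using (5.5), we get for $I\le j\le J$
$$|Z^0-Z^*|(t_j)\prec\Lambda^{J-I}\big(\Lambda^I\theta+m\varepsilon^{-8}\big)\prec\varepsilon .$$
Together with (5.7) and $z\in\mathcal G$, this shows that **$Z^0$ has phase at most $1/3$ at every $t_j$.**

**Step 6: amplification.** The particles $Z^0$ and $Z^1$ start at the same point. On $[0,t_0]$ they stay within $3\varepsilon$ of $(x_n,0)$. By (5.2), by (5.6) with $x'=x_n$, and by (5.7) and (5.8),
$$b^1-b^0=\ddot\Xi+O_\prec(\theta)\quad\text{on }[0,t_0].$$
Hence $P^1-P^0=\dot\Xi+O_\prec(\theta)$ there. Since the derivative of $p\mapsto\hat p$ is $\mathrm{Id}+O(\varepsilon)$ in this region, also $X^1-X^0=\Xi+O_\prec(\theta)$.

By (5.4) and $\tau\alpha=\Lambda^2\lambda$, the difference at $t_0$ is
$$(\Delta y,\Delta u)=d_0\big((e,0)+o(1)\big),\qquad d_0=L/\lambda .$$

We now apply Lemma 3.2(iii) $J$ times. This yields differences $d_j((e,0)+o(1))$ at the times $t_j$, with $d_j\asymp\Lambda^jL/\lambda=o(1)$. At each step we must check that $|b^1-b^0|=o(\Lambda^{4+j}L)$.

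* For $j<I$, (5.3) and (5.6)–(5.8) give $|b^1-b^0|\lesssim L/\tau^2=\Lambda^2L$.
* For $j\ge I$, we have $|b^1-b^0|\lesssim m\varepsilon^{-8}\le\Lambda^I\theta\prec\varepsilon\Lambda^jL$.

At $t_J$ we therefore have
$$P^1-P^0=q(e+o(1)),\qquad q\asymp\alpha d_J/\Lambda\gtrsim\ell\Lambda^{-2},\qquad|X^1-X^0|\lesssim\Lambda h\,q=o(\tau q).$$
On $[t_J,4\tau]$ the forces are $O(m\varepsilon^{-8})=o(q)$. Hence (5.1) holds at time $4\tau$. ∎

## 6. Proof of Theorem 1

**Finite cascades.** Fix $N$. At level $N$ take $J=0$, so that there is no wave. Let $f_N^0$ be a standard bump of mass $m_N$ and radius $\varepsilon_N$, centered at $(x_N,0)$. Let $f_N^1$ be its translate by $2\ell_N^3e_1$ in momentum.

The forces are $O(m_N\varepsilon_N^{-8})=o(\ell_N^3)$, so these two configurations are separated at level $N$. Apply Proposition 5.1 for $n=N-1,\dots,1$. We obtain classical solutions $(f^{N,i},F^{N,i})$, $i=0,1$, on $[0,1]$. Their data differ only in the stage of level $N$.

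For (NV), we multiply the data $(\phi,\partial_t\phi)$ by a fixed compactly supported cutoff equal to $1$ on $|x|\le3$, so that $\phi(0)\in L^2$. This does not affect the particles for $t\le1$.

**Convergence of the data.** By interpolation,
$$\|f_n\|_{C^\beta}\lesssim m_n^{1-\beta}\varepsilon_n^{-9}=\varepsilon_n^{91}.$$
By (2.4), (4.1) and Lemma 3.1(a), the field datum of stage $n$ has $H^\sigma$ norm $O(\ell_n^{3\delta})$. These bounds are summable, uniformly in $N$, and their sums tend to $0$ with $\ell_1$.

For fixed $n$, the data of stage $n$ lie in a compact subset of $C^\beta\times H^\sigma$ as $N$ varies. Indeed, $f_n$ is bounded in $C^1$ and $S_n(0)$ in $H^1$, both with fixed compact support. The remaining terms depend continuously on $f_n$.

By a diagonal argument, along a subsequence the data for $i=0$ and $i=1$ converge in $C^\beta\times H^\sigma$ to **the same** limit $(f_0,F_0)$.

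**Convergence of the solutions.** By Lemma 4.1, the $f^{N,i}$ are uniformly bounded and have a common compact support. By energy conservation, the fields are bounded in $L^\infty_tL^2_x$. Weak stability gives, along a further subsequence, two limits $(f^i,F^i)\in\mathcal W_1$ with data $(f_0,F_0)$.

**The limits differ.** Fix $n$. Let $\varphi(x)$ be a cutoff equal to $1$ on $B(x_n,\ell_n)$ and supported in $B(x_n,\tau_n/2)$. At time $4\tau_n$, only particles of level $n$ meet its support.

By causality they move as in the configuration of levels $n,\dots,N$. So they satisfy (5.1), and $Q=1+O(m_n\varepsilon_n^{-8})$ at that time. For all $N>n$, therefore,
$$\Big|\iint\varphi(x)\,p\,\big(f^{N,1}-f^{N,0}\big)(4\tau_n)\,dx\,dp\Big|\ge\tfrac12m_n\ell_n^3 .$$
This bound passes to the limit. Hence $f^0(4\tau_n)\ne f^1(4\tau_n)$ for every $n$.

**Global extension.** For (VM), restart at $t=1$ with the existence theorem of [DL, R]. It applies to bounded finite-energy data satisfying the constraints.

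For (NV), the approximating data are smooth and compactly supported, so the approximating solutions are global by [C]. Since $\sigma>1/2$, the uniform bounds and the compactness argument of [CR, §3] apply to them on every bounded time interval. ∎

## 7. Proof of Theorem 2

The proof rests on the fact that $T_p$ can be inverted on waves, because particles are slower than light. This idea goes back to [GS, BGP, JM]. We use two further standard results:

* the Strichartz estimate $\|e^{it|\nabla|}u\|_{L^2([0,T];L^\infty(\mathbb R^3))}\lesssim\|u\|_{H^s}$ for $s>1$;
* the superposition principle [AGS, Thm. 8.2.1]: a nonnegative finite-mass solution of a continuity equation with integrable flux is carried by a measure on integral curves.

Constants now depend on the solutions and on $T$.

**Step 1: particles and a bound on the field.** Let $(f,F)\in\mathcal W_T$. For (VM), apply the superposition principle to $f$. For (NV), $\phi$ is bounded and in $H^1$, and $e^{-\phi}f$ solves the continuity equation. Apply the principle to it and reweight the curves by $e^{\phi(0,X(0))}$.

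In both cases we get a measure $\mathfrak m$ on solutions of (2.1), with initial marginal $f_0$ and with uniformly bounded marginal densities. In particular, Sobolev functions obey the chain rule along almost every curve. Section 2 applies to $\mathfrak m$. By (2.4),
$$F=F^{\rm vac}+\int F_\Gamma\,d\mathfrak m,\qquad F^{\rm vac}=\sum_\pm e^{\pm it|\nabla|}F_\pm,$$
where $F_\pm\in H^s$ for some $s>1$ and $F_\pm$ depend only on the data.

By (2.2) and (2.3),
$$|F|\le|F^{\rm vac}|+C+C\,\Box^{-1}|F|,$$
where $\Box^{-1}$ is the retarded solution operator with zero data. Iterate this inequality once. The operator $\Box^{-1}$ maps $L^2_tL^\infty_x$ into $L^\infty$, and $\Box^{-2}$ has the bounded kernel $\frac1{8\pi}\mathbf 1_{t>|x|}$. Hence $F\in L^2_tL^\infty_x$.

**Step 2: a normal form.** Let $\omega$ now be a parameter, with momentum component $p$, ranging in a compact convex set that contains all particle states. We claim that
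$$\mathcal N(\omega)F=T_p\mathsf A(t,x,\omega)+\mathsf B(t,x,\omega).\tag{7.1}$$

For the vacuum part, take $\mathsf B=0$ and
$$\mathsf A=\mathcal N(\omega)\sum_\pm(\pm i|\nabla|+\hat p\cdot\nabla)^{-1}e^{\pm it|\nabla|}F_\pm .$$
For the retarded part, the formula for $\nabla_{t,x}t_r$ shows that the acceleration terms cancel in
$$\nabla_{t,x}U_\Gamma-T_p\Big[\frac{(1,-\mathbf n)}{1-\mathbf n\cdot\hat p}\,U_\Gamma\Big].$$
So the retarded part contributes
$$\int a_1(R,\omega_\Gamma(t_r),\omega)\,d\mathfrak m\ \text{ to }\mathsf A,\qquad\int a_2(R,\omega_\Gamma(t_r),\omega)\,d\mathfrak m\ \text{ to }\mathsf B,$$
with $a_i$ smooth and homogeneous of degree $-i$ in $R$. This proves (7.1).

We use (2.3) and Step 1 for the retarded part, and Strichartz with Sobolev embedding in $x$ and $\omega$ for the vacuum part. They give a function $M\ge1$ in $L^2_{\rm loc}(\mathbb R)$ such that
$$|\mathsf A|+|\mathsf B|\lesssim1,\qquad|\nabla_{t,x}\mathsf A|\lesssim M(t).$$
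The same bounds hold for two derivatives in $\omega$.

Enlarge $M$ to dominate the maximal function of $\mathbf 1_{[0,T]}\|F(t)\|_\infty$. Then particles satisfy $|\omega(t)-\omega(t')|\lesssim M(t)|t-t'|$.

**Step 3: comparison.** Take a second solution with the same data, marked by primes, and choose a common $M$. Couple the two particle measures through the initial point. Put
$$w(t)=\operatorname*{ess\,sup}|\omega(t)-\omega'(t)|,\qquad d(t)=\int_0^tw,\qquad\Omega(d)=d\log(1/d).$$
The function $w$ is continuous, and $|X-X'|\le d$. It suffices to show that if $w$ vanishes up to some time, it vanishes slightly longer. So we may assume that $w$ and $d$ are small.

For $x,x'$ in a bounded set with $|x-x'|\le d=d(t)$, and for equal parameters $\omega$, we have
$$|\mathsf A-\mathsf A'|+|\partial_\omega\mathsf A-\partial_\omega\mathsf A'|+|\mathsf B-\mathsf B'|\lesssim M(t)\,\Omega(d),\tag{7.2}$$
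where unprimed terms are evaluated at $x$ and primed terms at $x'$.

To see this, note that the vacuum part contributes $O(M(t)d)$. By (2.3), pairs with $r\le Cd$ contribute $O(d)$. For the other pairs, the retarded times and the vectors $R$ differ by $O(d)$. By (2.3), these pairs contribute at most
$$C\int_{Cd}^C\Big(\frac dr+w(t-r)+d\,M(t-r)\Big)dr\lesssim\Omega(d).$$

Along a particle, (7.1) reads
$$\dot\omega=\frac d{dt}\mathsf A-\partial_\omega\mathsf A\,\dot\omega+\mathsf B .$$
Subtract the equations for a coupled pair, put $\zeta=\omega-\omega'$, and integrate by parts:
$$\zeta(t)=\big[\mathsf A-\mathsf A'-\partial_\omega\mathsf A\,\zeta\big](t)+\int_0^t\Big[\Big(\frac d{dt}\partial_\omega\mathsf A\Big)\zeta-(\partial_\omega\mathsf A-\partial_\omega\mathsf A')\dot\omega'+\mathsf B-\mathsf B'\Big].$$
By Taylor's formula and (7.2), for almost every $t$,
$$w\lesssim w^2+M\Omega(d)+Y,\qquad Y(t):=\int_0^t\big(Mw+M^2\Omega(d)\big)\ge d(t).$$
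Absorbing $w^2$ gives $w\lesssim M\Omega(Y)$, and hence $\dot Y\lesssim M^2\Omega(Y)$. Since $M^2$ is integrable, Osgood's lemma gives $Y=0$. The particles coincide, and so do the solutions. ∎

## 8. Energy conservation for Nordström–Vlasov

**Proposition 3.** *The weak solutions constructed in [CR] conserve energy at every time.*

*Proof.* On bounded time intervals these solutions have bounded $f$, finite kinetic energy, and $\mu\in L^\infty_tL^2_x$. They also satisfy $f\le Ce^{4\phi}$, since this holds for the approximations in [CR] and $\phi_n\to\phi$ almost everywhere. By linear theory, $\phi\in C_tH^1\cap C^1_tL^2$, and the field energy has derivative $-\int\mu\,\partial_t\phi$.

The weak form of the Vlasov equation is
$$\frac d{dt}\iint f\psi=\iint f\,\mathcal T\psi,\qquad\mathcal T=T_p+K(p)F\cdot\nabla_p+T_p\phi .$$
Take
$$\psi=p^0\chi\big(e^{\max(\phi,-k)}p^0/R\big),$$
where $\chi$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. This function is bounded, has bounded momentum support, and has $(t,x)$-derivatives in $L^2$. It is therefore admissible, by mollification and a spatial cutoff.

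On $\{\phi>-k\}$, a direct computation gives
$$\mathcal T\psi=\big(\chi(s)+s\chi'(s)\big)\frac{\partial_t\phi}{p^0},\qquad s=e^\phi p^0/R .$$
On $\{\phi\le-k\}$ we have $f\le Ce^{-4k}$ and $|\mathcal T\psi|\lesssim p^0|F|\,\mathbf 1_{p^0\le2Re^k}$. This region contributes at most $CR^4\iint_{\phi\le-k}|F|\,dx\,dt$, which tends to $0$ as $k\to\infty$.

Let $k\to\infty$ and then $R\to\infty$. By dominated convergence, the kinetic energy changes by $\int_0^t\!\int\mu\,\partial_t\phi$. This cancels the change in the field energy. ∎
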